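\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\bd}{\partial}
\newcommand{\Hil}{\mathcal H}
\newcommand{\St}{\operatorname{St}}

\begin{document}
\title[Codimension one subgroups and quasi-isometries]{Codimension one subgroups and quasi-isometries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two torsion-free hyperbolic groups which act freely and cocompactly on the same simply connected complex. The first splits over a malnormal quasi-convex subgroup. The second has no codimension one subgroup, so none of its finite index subgroups splits. Hence, in contrast with the theorems of Stallings and Bowditch, the existence of a codimension one subgroup or of a virtual splitting is not a quasi-isometry invariant of hyperbolic groups, and cannot be characterized by any topological or quasi-conformal property of the boundary.
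\end{abstract}
\maketitle

\section{Introduction}

A subgroup $H$ of a finitely generated group $G$ has codimension 1 if the quotient by $H$ of a Cayley graph of $G$ has at least two ends. Edge groups of non-trivial splittings are the basic examples. A codimension 1 subgroup exists exactly when $G$ acts on a $CAT(0)$ cube complex without a fixed point, and groups with no such subgroup are said to have property $FW$ (see \cite{Sa,Co}). This property passes to finite index subgroups and implies property $FA$.

Splittings over small subgroups can be seen in the large scale geometry. For finite edge groups this is Stallings' theorem. Bowditch \cite{B} proved that a one-ended hyperbolic group, other than a virtual surface group, splits over a 2-ended group if and only if its boundary has a local cut point. Quasi-isometry invariance has since been established for 2-ended splittings of finitely presented groups \cite{P2} and, under additional hypotheses, for splittings and codimension 1 subgroups of Poincar\'e duality type \cite{MSW,P3,Ma}. Recently Bensaid, Genevois and Tessera \cite{BGT} showed that, for the groups in Bowditch's theorem, a 2-ended splitting is equivalent to coarse separation by sets of subexponential growth.

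Papasoglu \cite{P1} asked whether Bowditch's theorem has a counterpart for more complicated edge groups. Delzant and Papasoglu \cite{DP} ruled out the most natural candidate, by constructing hyperbolic groups with property $FA$ whose boundaries have large dimension and are separated by Cantor sets. Their Cantor sets, however, are limit sets of codimension 1 subgroups. So it remained possible that codimension 1 subgroups, or splittings of finite index subgroups, are always detected by the boundary with its quasi-conformal structure, that is, by the quasi-isometry class. Outside the class of hyperbolic groups this was known to fail, since a group with property $(T)$ can be quasi-isometric to a direct product with $\mathbb Z$ (\cite[Theorem 3.6.5]{BHV}, see also \cite{FG}). That example depends on an infinite center. To our knowledge no hyperbolic example was known.

We show here that no such criterion exists, even for quasi-convex edge groups and even for groups with a common geometric model. \emph{There are torsion-free hyperbolic groups $G,G'$, acting freely and cocompactly on the same simply connected complex, such that $G$ is a non-trivial amalgam over a malnormal quasi-convex subgroup and $G'$ has no codimension 1 subgroup} (Theorem \ref{main}). Their common boundary may be taken of arbitrarily large dimension.

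We start from two non-commensurable lattices $Q,Q'$ of an affine building $Y$. The covering maps $Y\to Q\backslash Y$ are the solutions of a local coloring problem, which has a $Q$-invariant solution and no $Q'$-periodic one. Using small cancellation over free products we build a hyperbolic complex to which all type-preserving automorphisms of $Y$ lift, and $G,G'$ are the groups of lifts of $Q,Q'$. The invariant coloring gives a splitting of $G$. A codimension 1 subgroup of $G'$ would give a $Q'$-periodic coloring.

Several of the ingredients are borrowed. The shape of the construction is that of Rips \cite{R}. Relators read on expanders were used to obtain property $(T)$ by Gromov, Silberman and Ollivier--Wise \cite{Gr,Si,OW}. Lemma \ref{leaf} follows Garland's method in the form given to it in \cite{Z,DJ}. The use of lattices to produce aperiodic tilings goes back to Mozes \cite{Mo}. Finally, we rely on the recent discovery of a hyperbolic group which is not residually finite \cite{OAI,ST}. It enters only through Theorem \ref{nofinite}.

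\section{Preliminaries}

Let $G$ act freely and cocompactly on a connected locally finite complex $X$, and let $H\leq G$. A set of cells is \emph{$H$-finite} if it lies in finitely many $H$-orbits.

\begin{Def}
An \emph{$H$-cut} is an $H$-invariant set $W$ of vertices such that the set $\delta W$ of edges with exactly one endpoint in $W$ is $H$-finite. It is \emph{trivial} if $W$ or its complement $W^c$ is $H$-finite.
\end{Def}

Thus $H$ has codimension 1 if and only if there is a non-trivial $H$-cut. We will use that a countable group has property $(T)$ if and only if each of its isometric actions on a real Hilbert space has a fixed point \cite{BHV}. The next lemma is well known.

\begin{Lem}\label{side}
Let $W$ be an $H$-cut, let $P\leq G$ have property $(T)$ and let $B$ be a finite union of $P$-orbits of vertices. Then $B\cap W$ or $B\cap W^c$ is $H$-finite.
\end{Lem}
\begin{proof}
For a vertex $x$ put $S_x=\{Hg: gx\in W\}\subset H\backslash G$. Given $x,x'$, fix a path joining them. If $Hg\in S_x\triangle S_{x'}$ then the $g$-translate of the path meets $\delta W$, so $S_x\triangle S_{x'}$ is finite. In particular right multiplication by $P$ preserves the affine space $1_{S_x}+\ell^2(H\backslash G)$. A fixed point is constant on the orbit $H\backslash HP$. So $S_x$ contains either finitely many, or all but finitely many, points of this orbit, and the same alternative holds for every $x$.
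\end{proof}

\begin{Def}
A subgroup $P$ with property $(T)$ is \emph{active} if $P\cap H$ has infinite index in $P$. Its orbits are then not $H$-finite, so exactly one of $W,W^c$ contains each of them up to an $H$-finite set. We call this set the \emph{side} of $P$.
\end{Def}

Two active subgroups which lie in a common subgroup with property $(T)$ have the same side. Sides are unaffected by conjugating by an element of $H$, and by changing $W$ on an $H$-finite set. If $P$ has no non-trivial finite quotient and is not active, then $P\leq H$. We obtain such groups $P$ from the following result.

\begin{Thm}[\cite{OAI} and \cite{KW}; see also \cite{ST}]\label{nofinite}
There is a non-trivial torsion-free hyperbolic group with no non-trivial finite quotient.
\end{Thm}

\begin{Cor}\label{T}
Every torsion-free hyperbolic group $J$ embeds in a non-elementary torsion-free hyperbolic group $T$ which has property $(T)$ and no non-trivial finite quotient.
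\end{Cor}
\begin{proof}
Two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind \cite{Ol}. Let $T_0$ be such a quotient of the group of Theorem \ref{nofinite} and of a group with property $(T)$. By \cite[Theorem 2.4]{Os2}, $J*T_0$ has a non-elementary torsion-free quotient $T$ onto which $T_0$ surjects, in which $J$ embeds, and which is hyperbolic relative to $J$. Then $T$ is hyperbolic.
\end{proof}

We fix such a group $T$. Centralizers of non-trivial elements have infinite index in $T$, so by B.~H.~Neumann's lemma on coverings by cosets:
\begin{equation}\label{conj}
\text{for finite $E,E'\subset T-\{1\}$ there is $h\in T$ with $hEh^{-1}\cap E'=\emptyset$.}
\end{equation}
For a finite set $U\subset T$, let $\|U\|$ be the supremum of the norms of $\frac1{|U|}\sum_{u\in U}\pi(u)$ over all orthogonal representations $\pi$ of $T$ without non-zero invariant vectors. Translating or conjugating $U$ does not change $\|U\|$.

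\begin{Lem}\label{U}
For every large integer $D$ there is $U\subset T$ with $|U|=D$ and $\|U\|\leq 1/20$.
\end{Lem}
\begin{proof}
By property $(T)$, a finite symmetric generating set containing $1$ has norm less than 1. Given finite sets $U_1,U_2$, by (\ref{conj}) we may conjugate $U_2$ so that $U_1^{-1}U_1\cap U_2U_2^{-1}=\{1\}$. The product map is then injective on $U_1\times U_2$, so $\|U_1U_2\|\leq\|U_1\|\|U_2\|$. Hence there is $U_0$ with $\|U_0\|\leq1/40$. For $D\geq40|U_0|$ take a union of disjoint translates of $U_0$ together with fewer than $|U_0|$ further elements.
\end{proof}

For a prime $p\equiv1 \pmod 4$ there are finite connected bipartite $(p+1)$-regular graphs of arbitrarily large girth whose averaging operator has second eigenvalue at most $2\sqrt p/(p+1)$ \cite{LPS}. We fix $p$ so large that this number is at most $1/200$ and that there is a set $U$ as in Lemma \ref{U} with $|U|=p+1$. We call these graphs \emph{Ramanujan graphs}.

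\begin{Lem}\label{pair}
Let $P$ be generated by two homomorphic images $T_1,T_2$ of $T$. Let $\Theta$ be a Ramanujan graph, with vertex classes $1$ and $2$. At each vertex $z$ let the edges $a$ be labelled bijectively by the elements $\tau(z,a)$ of a conjugate of $U$, which we read in $T_j$ if $z$ is in class $j$. Suppose that there are $g_z\in P$ with $g_z\tau(z,a)=g_{z'}\tau(z',a)$ for every edge $a=zz'$. Then $P$ has property $(T)$. Moreover, in an orthogonal representation of $P$ without non-zero invariant vectors,
\begin{equation}\label{angle}
|\langle\xi_1,\xi_2\rangle|\leq\tfrac19\|\xi_1\|\|\xi_2\|\quad\text{whenever $\xi_j$ is $T_j$-invariant, $j=1,2$.}
\end{equation}
\end{Lem}
\begin{proof}
Let $P$ act isometrically on a Hilbert space, and let $p_j$ be the projection to the non-empty fixed set of $T_j$. Let $\xi_2$ be fixed by $T_2$ and put
$$\xi_1=p_1\xi_2,\quad \xi_2'=p_2\xi_1,\quad d=\|\xi_1-\xi_2\|,\quad d'=\|\xi_1-\xi_2'\|.$$
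Define $f(z)=g_z\xi_j$ for $z$ in class $j$. Adjacent vertices have images at distance $d$. Let $\Delta f(z)$ be $f(z)$ minus the mean of $f$ over the neighbors of $z$. For the uniform probability measure on the vertices we have $\langle f,\Delta f\rangle=d^2/2$, so
$$\|\Delta f\|^2\geq\Big(1-\frac1{200}\Big)\frac{d^2}2 .$$
If $z$ is in class 1, its neighbors map to the points $g_z\tau(z,a)\xi_2$. Since $\xi_2-\xi_1$ is orthogonal to the $T_1$-invariant vectors, $\|\Delta f(z)\|^2\leq d^2/400$. If $z$ is in class 2, write $\xi_1-\xi_2=(\xi_2'-\xi_2)+(\xi_1-\xi_2')$. The first term is $T_2$-invariant and the second is orthogonal to the $T_2$-invariant vectors. So $\|\Delta f(z)\|^2\leq(d^2-d'^2)+d'^2/400$. These estimates give $399d'^2\leq3d^2$, hence $d'\leq d/10$.

The same holds with $T_1,T_2$ exchanged. So in the sequence
$$\xi_2,\ p_1\xi_2,\ p_2p_1\xi_2,\ \dots$$
each step is at most a tenth of the previous one, and the sequence converges to a fixed point of $P$. For a linear action without non-zero invariant vectors the limit is $0$. Then $\|p_1\xi_2\|\leq d/9\leq\|\xi_2\|/9$, which is (\ref{angle}).
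\end{proof}

Let $Y$ be the building of $SL_3(\mathbb Q_{13})$ and let $L$ be its group of type-preserving automorphisms. This is a simply connected 2-dimensional simplicial complex with three types of vertices, in which each edge lies in 14 triangles. Each vertex link is the incidence graph of a projective plane of order 13. It has 366 vertices, and the eigenvalues of its adjacency matrix are $\pm14$, which are simple, and $\pm\sqrt{13}$. We write $\St(v)$ for the closed star of a vertex $v$.

The prime 13 splits in $\mathbb Q(\sqrt{-1})$ and in $\mathbb Q(\sqrt{-3})$. Consider the special unitary groups of the standard Hermitian form in three variables over these two fields. They are compact over $\mathbb R$, so their groups of $\mathbb Z[1/13]$-points are uniform lattices in $SL_3(\mathbb Q_{13})$. Let $Q,Q'\leq L$ be torsion-free subgroups of finite index in these lattices. They act freely and cocompactly on $Y$. By residual finiteness we may assume that $M=Q\backslash Y$ is simplicial and that each star of $Y$ maps isomorphically to a star of $M$. The two algebraic groups are not isomorphic over $\mathbb Q$, since only the first splits over $\mathbb Q_5$. So by Margulis' superrigidity theorem \cite[Chapter VIII]{Mar}, $Q$ and $Q'$ have no isomorphic subgroups of finite index.

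\begin{Def}
A \emph{color at $v$} is an isomorphism from $\St(v)$ to the star of a vertex of $M$, taking $v$ to that vertex. Colors $c$ at $v$ and $c'$ at $v'$ \emph{conflict} if either $v=v'$ and $c\neq c'$, or $v,v'$ are adjacent and $c,c'$ differ on the edge $vv'$. A \emph{coloring} is a choice of a color at each vertex of $Y$, no two of which conflict.
\end{Def}

There are finitely many colors at each vertex, and $L$ acts on colors and on colorings.

\begin{Lem}\label{color}
There is a $Q$-invariant coloring. No coloring is invariant under a finite index subgroup of $Q'$.
\end{Lem}
\begin{proof}
The quotient map $Y\to M$ gives a $Q$-invariant coloring. Given any coloring $(c_v)$, put $\varphi(v)=c_v(v)$. As there are no conflicts, $\varphi$ agrees with $c_v$ on the vertices of $\St(v)$, so it defines a covering map $Y\to M$. If the coloring were invariant under a finite index subgroup $Q'_0\leq Q'$, then $Q_0'\backslash Y$ would be a finite cover of $M$, and $Q_0'$ would embed in $Q$ with finite index.
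\end{proof}

\section{Small cancellation theory over free products}

We use the graphical version of the theory. Let $F$ be a free product of finitely many infinite groups.

\begin{Def}
A \emph{graph over $F$} is a finite graph $\Theta$ in which every vertex $z$ is assigned a factor of $F$, adjacent vertices being assigned different factors, and the edges $a$ at $z$ carry distinct labels $\tau(z,a)$ from this factor. A reduced path which enters $z$ along $a$ and leaves along $b$ reads there the syllable $\tau(z,a)^{-1}\tau(z,b)$. The \emph{word} of the path is the sequence of syllables read at its interior vertices. We write $F/\Theta$ for the quotient of $F$ by the words read around closed paths.
\end{Def}

\begin{Thm}[Steenbock, Gruber]\label{sc}
Suppose that the factors of $F$ are torsion-free and hyperbolic, that distinct reduced paths of $\Theta$ never have the same word of length $n$, and that the girth of $\Theta$ is at least $\ell\geq20(n+2)$. Then $F/\Theta$ is torsion-free and hyperbolic, the factors embed in it, and it is hyperbolic relative to them. Every non-trivial element in the kernel of $F\to F/\Theta$ has syllable length at least $\ell/2$.
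\end{Thm}

See \cite[Theorem 1 and Lemma 1.3]{St}, and for relative hyperbolicity \cite[Theorem 2.9]{Gru}, which is restated in \cite[\S2.4]{GS}. To obtain the edge-labelled graphs used there, multiply the labels at each vertex on the left by a common element so that they are non-trivial, and subdivide the edges. Pieces then have syllable length at most $n+1$.

We need relators which are invariant under the non-discrete group $L$. The difficulty is that an element of $L$ may fix a large part of a relator and move the rest, creating a long piece. The following definitions are designed to prevent this.

Let $Y_1$ be the 1-skeleton of $Y$ with its edges subdivided at their midpoints. We call the vertices of $Y_1$ \emph{sites}. Let $I$ be a set of \emph{indices}, with an action of $L$ and an equivariant finite-to-one map to the set of sites. Let $K$ be a finite presentation complex of $T$ with one vertex. We form a complex $Z$ by attaching to $Y_1$, for each $i\in I$, a copy $K_i$ of $K$ at the site of $i$. The group $L$ acts on $Z$, taking $K_i$ to $K_{gi}$ by the identity of $K$.

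An index $i$ is \emph{near} a vertex $v$ of $Y$ if its site lies on a closed edge of $Y$ containing $v$. Transporting $\pi_1K_i$ to $v$ along this edge gives a subgroup $T_i\leq\pi_1(Z,v)$. We keep this notation for its images in quotients.

\begin{Def}
A \emph{rule at $v$} is one of the following.
\begin{itemize}
\item A \emph{tie}: a pair $(i_1,i_2)$ of distinct indices near $v$.
\item A \emph{clause} $i_1,\dots,i_m\Rightarrow y$: here $m\geq2$, the $i_r$ are distinct indices near $v$, and the \emph{conclusion} $y$ is either another index near $v$ or a loop of $Y_1$ based at $v$.
\end{itemize}
In both cases the $i_r$ are the \emph{premises}. The rule is \emph{determined} if every element of $L$ which fixes each premise also fixes $v$ and, for a clause, $y$.
\end{Def}

\begin{Thm}\label{rules}
Let $\mathcal R$ be an $L$-invariant set of determined rules, with finitely many at each vertex. One can attach 2-cells to $Z$, $L$-equivariantly, to obtain a locally finite complex $\hat Z$ with the following properties.
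\begin{enumerate}
\item For each tie at $v$, the subgroup $\langle T_{i_1},T_{i_2}\rangle$ of $\pi_1(\hat Z,v)$ has property $(T)$ and satisfies $(\ref{angle})$.
\item For each clause at $v$, the subgroup $\langle T_{i_1},\dots,T_{i_m}\rangle$ of $\pi_1(\hat Z,v)$ contains $T_y$ if $y$ is an index, and $y$ if $y$ is a loop.
\item If $\Gamma\leq L$ acts freely and cocompactly on $Y$, then $\pi_1(\Gamma\backslash\hat Z)$ is torsion-free and hyperbolic, and each $T_i$ embeds in it.
\item Suppose moreover that $\sigma:I\to\{+,0,-\}$ is $\Gamma$-invariant and takes both non-zero values. Suppose that no rule involves both an index of sign $+$ and one of sign $-$, and that every clause whose conclusion has non-zero sign has a premise of non-zero sign. Then $\pi_1(\Gamma\backslash\hat Z)$ is a non-trivial amalgam over a malnormal quasi-convex subgroup.
\end{enumerate}
\end{Thm}

\begin{proof}
There are finitely many $L$-orbits of rules. Choose a representative of each, choose $k$ larger than the number of premises of any rule, and put $\ell=100k^2$.

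To each representative, say at $v$, we associate finitely many \emph{model graphs}. In a model graph each vertex $z$ has an index $i(z)$, the edges at $z$ have distinct labels in $T$, and each edge $zz'$ is assigned a path of $Y_1$ from the site of $i(z)$ to that of $i(z')$. Except as stated below, this is the obvious path through $v$.

For a tie we take a Ramanujan graph of girth at least $\ell$. Its two classes get the indices $i_1,i_2$, and the edges at each vertex are labelled by a conjugate of $U$. For a clause we take cycles reading words
$$s\prod_{r=1}^{\ell}t_{r,1}t_{r,2}\cdots t_{r,m},\qquad 1\neq t_{r,j}\in T_{i_j}.$$
If $y$ is a loop there is one cycle, and $s=y$ is inserted in the path assigned to one edge. If $y$ is an index there is one cycle for each element $s$ of a finite generating set of $T_y$, and $s$ is read at a vertex with index $y$. We take this generating set to be a conjugate of a fixed one, $S$, with $S\cap S^{-1}=\emptyset$.

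Let $E(z)\subset T-\{1\}$ be the finite set of syllables which can be read at $z$. Choosing the conjugates and the elements $t_{r,j}$ one after the other and using (\ref{conj}), we arrange that:
\begin{itemize}
\item[(a)] the sets $E(z)$, over all vertices of all model graphs, are pairwise disjoint.
\end{itemize}
By construction we have also:
\begin{itemize}
\item[(b)] any $k$ consecutive vertices of a reduced path in a model graph carry all the premises of its rule.
\end{itemize}

A model graph $\Theta$ maps to $Z$: the edge $a=zz'$ goes to the loop $\tau(z,a)$ in $K_{i(z)}$, followed by the path assigned to $a$ and by the loop $\tau(z',a)^{-1}$ in $K_{i(z')}$. The translate $g\Theta$ of this map by $g\in L$ depends only on the translate of the rule. We obtain $\hat Z$ by attaching 2-cells along a basis of $\pi_1\Theta$, for every model graph and every one of its translates. Now (1) follows from Lemma \ref{pair}, with $g_z$ the element read along any path from a base vertex to $z$, and (2) is clear.

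We prove (3). The group $\Gamma$ acts freely on sites, indices and rules. A maximal tree in $\Gamma\backslash Y_1$ identifies $\pi_1(\Gamma\backslash Z)$ with
$$F=F_0*\big(\mathop{*}_{\Gamma\backslash I}T\big),\qquad F_0=\pi_1(\Gamma\backslash Y_1).$$
Take the disjoint union of one graph $g\Theta$ from each $\Gamma$-orbit. The path assigned to an edge gives an element of $F_0$. When this element is not trivial, insert in the edge a vertex with factor $F_0$ at which it is read. When it is trivial, the indices at the two ends lie in different $\Gamma$-orbits: otherwise they would have the same site, and so would be equal. We obtain a graph $\Theta_\Gamma$ over $F$, of girth at least $\ell$, with $\pi_1(\Gamma\backslash\hat Z)=F/\Theta_\Gamma$.

We claim that
\begin{itemize}
\item[(c)] two reduced paths of $\Theta_\Gamma$ coincide if they have the same word and this word has at least $k$ syllables from copies of $T$.
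\end{itemize}
Say the paths lie in $g\Theta$ and $g'\Theta'$. By (a), $\Theta=\Theta'$, and the first $k$ such syllables are read by both paths at the same vertices $z_1,\dots,z_k$ of $\Theta$. The indices $g\,i(z_1)$ and $g'i(z_1)$ give the same factor of $F$, so after multiplying $g'$ by an element of $\Gamma$ they are equal. The $F_0$-syllables agree, so the two paths of $Y_1$ leading to the next index end at the same site. The next indices lie in one $\Gamma$-orbit and have the same site, so they are equal too. Inductively $g\,i(z_r)=g'i(z_r)$ for all $r\leq k$. By (b), $g^{-1}g'$ fixes every premise. The rule is determined, so $g\Theta=g'\Theta$. The two paths therefore lie in the same component of $\Theta_\Gamma$ and run together from $z_1$ to $z_k$. Since the labels at each vertex are distinct and the words are equal, they coincide.

No two $F_0$-vertices are adjacent, so by (c) Theorem \ref{sc} applies with $n=2k$. This proves (3).

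We prove (4). Write $F=F_C*F_+*F_-$, where $F_\pm$ is the product of the copies of $T$ of sign $\pm$ and $F_C$ is the product of the remaining factors. Write $\Theta_\Gamma=\Theta_0\sqcup\Theta_+\sqcup\Theta_-$, where $\Theta_\pm$ consists of the components containing a vertex of sign $\pm$. Theorem \ref{sc} applies to $\Theta_0$, so $C=F_C/\Theta_0$ is torsion-free and hyperbolic. Since $\ell/2>4k$, the elements of $F_C$ of syllable length less than $2k$ have distinct images in $C$.

Call a vertex \emph{signed} if it has an index of non-zero sign. By (b) and the hypothesis on $\sigma$, among any $k$ consecutive indexed vertices of a reduced path in $\Theta_\pm$ there is a signed one. So the complement of the signed vertices in $\Theta_\pm$ is a union of trees, and a path crossing one of these trees reads a reduced word of $F_C$ of length less than $2k$. Collapse each of these trees, unless it is just an open edge, to one vertex with factor $C$. Label the edges at this vertex by the elements read from a base point in the tree to its ends. These labels are distinct in $C$. We obtain graphs $\Theta'_\pm$ over the free product of $C$ and the signed copies of $T$, of girth at least $\ell/k=100k$, and
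$$\pi_1(\Gamma\backslash\hat Z)=(C*F_+*F_-)/(\Theta'_+\sqcup\Theta'_-).$$
A word of length $2k$ read in $\Theta'_+\sqcup\Theta_-'$ has at least $k$ signed syllables. Each of its $C$-syllables comes from a unique reduced word of $F_C$ of length less than $2k$. So it determines the word read by the corresponding path of $\Theta_\Gamma$, and by (c) it determines the path.

Theorem \ref{sc} applies again. Thus $C$ embeds in the torsion-free hyperbolic group $\pi_1(\Gamma\backslash\hat Z)$, which is hyperbolic relative to $C$ and the signed copies of $T$. It follows that $C$ is malnormal and quasi-convex, and meets these copies trivially \cite{Os1}. Putting $G_\pm=(C*F_\pm)/\Theta'_\pm$, the presentation above reads $G_+*_CG_-$. Each of $G_\pm$ contains a signed copy of $T$, so it is different from $C$.
\end{proof}

\section{The example}

\begin{Thm}\label{main}
Let $J$ be any torsion-free hyperbolic group. There are torsion-free hyperbolic groups $G,G'$, both containing $J$, such that:
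\begin{itemize}
\item $G$ and $G'$ act freely and cocompactly on the same locally finite simply connected 2-complex.
\item $G=G_+*_CG_-$, where $C\neq G_\pm$ and $C$ is malnormal and quasi-convex in $G$.
\item $G'$ has no codimension 1 subgroup.
\end{itemize}
\end{Thm}

\begin{proof}
Take $T$ containing $J$, as in Corollary \ref{T}. We apply Theorem \ref{rules} with two kinds of indices.
\begin{itemize}
\item A \emph{marked edge} $\kappa$ is an edge of $Y$ with an ordering of the 14 triangles containing it. Its site is the midpoint of the edge.
\item A \emph{signed color} is a triple $(v,c,\epsilon)$, where $c$ is a color at $v$ and $\epsilon\in\{+,-\}$. Its site is $v$.
\end{itemize}
A \emph{frame at $v$} is a pair of marked edges whose underlying edges are $vu$ and $vu'$, where $u,u'$ are distinct and have the same type. A collineation of a projective plane which fixes all points of two lines is the identity, and the dual statement holds as well. So an element of $L$ which fixes a frame at $v$ fixes $\St(v)$ pointwise. It then fixes every marked edge at $v$ and every color at $v$.

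The rules at $v$ are the following, with the premises taken in all possible orders.
\begin{itemize}
\item[(R1)] The two members of each frame at $v$ are tied.
\item[(R2)] Each marked edge at $v$ is tied to each $(v,c,\epsilon)$.
\item[(R3)] $(v,c,\epsilon)$ is tied to $(v',c',\epsilon)$ whenever $v'$ is adjacent to $v$.
\item[(R4)] $(v,c,+)$ is tied to $(v',c',-)$ whenever $c$ and $c'$ conflict.
\item[(R5)] Each frame at $v$ implies every other marked edge at $v$, and the boundary loop of every triangle at $v$.
\item[(R6)] For each neighbor $v'$ of $v$ and each sign $\epsilon$, each frame at $v$ together with all the indices $(v',c',\epsilon)$ implies every $(v,c,\epsilon)$.
\end{itemize}
These rules are determined. Indeed, the premises of each tie include a frame at $v$ or an index with site $v$, and the premises of each clause include a frame at $v$.

Let $X$ be the universal cover of $\hat Z$ and put
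$$N=\pi_1\hat Z,\qquad G=\pi_1(Q\backslash\hat Z),\qquad G'=\pi_1(Q'\backslash\hat Z).$$
Both $G$ and $G'$ act freely and cocompactly on $X$. By Theorem \ref{rules} they are torsion-free and hyperbolic, and they contain $J$.

Let $(c_v)$ be the $Q$-invariant coloring of Lemma \ref{color}. Put $\sigma(v,c_v,\epsilon)=\epsilon$, and $\sigma=0$ on all other indices. Only the rules (R4) could involve two opposite signs, and they do not, because the $c_v$ do not conflict. Each clause (R6) has the premise $(v',c_{v'},\epsilon)$, of non-zero sign. So Theorem \ref{rules}(4) gives the splitting of $G$.

It remains to study $G'$, which acts on $\hat Z$ through $G'/N=Q'$. A \emph{node} is a vertex of $X$ lying over a vertex of $Y$. Two nodes are \emph{adjacent} if they are joined by a lift of an edge of $Y$. A node $x$ over $v$ identifies $\pi_1(\hat Z,v)$ with the deck group $N$. We write $T_i(x)\leq N$ for the subgroup corresponding to $T_i$. It is the stabilizer of a lift of $K_i$, and it acts transitively on the vertices of this lift. If $x,x'$ are adjacent and the site of $i$ lies on the closed edge of $Y$ below $xx'$, then $T_i(x)=T_i(x')$.

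Let $A(x)$ be generated by the groups $T_\kappa(x)$, for all marked edges $\kappa$ at $v$. By (R5) it is already generated by the two groups of any frame, and it contains the elements given by the triangles at $v$. By (R1) it has property $(T)$.

Let $Z_0$ be the union of $Y_1$ and the $K_\kappa$. A \emph{leaf} is a component $\Lambda$ of the preimage of $Z_0$ in $X$. Each vertex of $X$ lies in exactly one leaf. The stabilizer $G'_\Lambda$ maps onto $Q'$, and $G'_\Lambda\backslash\Lambda=Q'\backslash Z_0$. We note two facts.
\begin{itemize}
\item[(i)] Any two nodes of $\Lambda$ are connected by a sequence of moves, each of which takes a node $x$ either to an adjacent node or to a node in $A(x)x$.
\item[(ii)] The group $N\cap G'_\Lambda$ is transitive on the nodes of $\Lambda$ over a given vertex, and it is generated by the groups $A(x)$ with $x\in\Lambda$.
\end{itemize}
The last statement holds because $Y$ is simply connected, so that $\pi_1Z_0$ is generated by the conjugates of the groups $\pi_1K_\kappa$ and of the boundaries of triangles.

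\begin{Lem}\label{leaf}
The stabilizer $G'_\Lambda$ of a leaf has property $(T)$.
\end{Lem}
\begin{proof}
Let $G'_\Lambda$ act isometrically on a Hilbert space $\Hil$. Consider the equivariant maps $f$ from the nodes of $\Lambda$ to $\Hil$ such that $f(x)$ is fixed by $A(x)$ for every $x$. They form a non-empty affine Hilbert space, namely the product of the fixed sets of the groups $A(x)$ over a finite set $V$ of orbit representatives. The set $V$ is in bijection with the vertices of $Q'\backslash Y$. For an edge $e$ of $Y$ let $d(e)=\|f(x)-f(x')\|$, where $xx'$ is any lift of $e$ to $\Lambda$. This depends only on the $Q'$-orbit of $e$. Let $E(f)$ be the sum of $d(e)^2$ over these orbits.

Let $x$ lie over $v$. For $u$ in the link of $v$, let $x_u$ be the node over $u$ adjacent to $x$, and put $g_x(u)=f(x_u)-f(x)$. Suppose that $vuu'$ is a triangle. The node over $u'$ adjacent to $x_u$ is joined to $x_{u'}$ by a lift of the boundary of this triangle. So it lies in $A(x_{u'})x_{u'}$, and $f$ takes the same value on it as on $x_{u'}$. Therefore
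$$2\langle g_x(u),g_x(u')\rangle=d(vu)^2+d(vu')^2-d(uu')^2 .$$
Sum this over all corners of triangles, modulo $Q'$. Each edge lies in 14 triangles, so
\begin{equation}\label{garland}
\sum_{x\in V}\sum_{uu'}\langle g_x(u),g_x(u')\rangle=7E(f),\qquad\sum_{x\in V}\sum_u\|g_x(u)\|^2=2E(f),
\end{equation}
where $uu'$ runs over the unoriented edges of the link.

Fix $x$ and write $g_x=g^0+g^1$, where $g^0(u)$ is invariant under the linear part of $A(x)$ and $g^1(u)$ is orthogonal to all such vectors. Put $m_x=\sum_ug^0(u)$. The spectrum of the link gives
$$\sum_{uu'}\langle g^0(u),g^0(u')\rangle\leq\frac{\sqrt{13}}2\sum_u\|g^0(u)\|^2+\frac7{366}\|m_x\|^2 .$$
If $\kappa$ is a marking of $vu$ then $T_\kappa(x)\leq A(x)\cap A(x_u)$, so $g^1(u)$ is $T_\kappa(x)$-invariant. Hence, by (R1) and (R5), the inequality (\ref{angle}) holds for $g^1(u),g^1(u')$ whenever $u,u'$ are distinct and of the same type. View the link as a projective plane. For each line $w$ we get
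$$\Big\|\sum_{u\in w}g^1(u)\Big\|^2\leq\Big(1+\frac{13}9\Big)\sum_{u\in w}\|g^1(u)\|^2 .$$
Each point lies on 14 lines and $14\cdot\frac{22}9<36$. So by the Cauchy--Schwarz inequality
\begin{align*}
\sum_{uu'}\langle g^1(u),g^1(u')\rangle&\leq6\Big(\sum_{\text{lines}}\|g^1\|^2\Big)^{1/2}\Big(\sum_{\text{points}}\|g^1\|^2\Big)^{1/2}\\
&\leq3\sum_u\|g^1(u)\|^2 .
\end{align*}
Adding the two estimates and using (\ref{garland}), we obtain
$$7E(f)\leq6E(f)+\sum_{x\in V}\|m_x\|^2 .$$

The gradient of $E$ in the variable $f(x)$ is $-2m_x$. So $\|\nabla E\|^2\geq4E$ everywhere. Since $E$ is a continuous quadratic function, for some fixed $t\in(0,\frac12)$ we have
$$0\leq E(f-t\nabla E(f))\leq E(f)-\tfrac t2\|\nabla E(f)\|^2\leq(1-2t)E(f).$$
When this step is iterated, the energies and the lengths of the steps decay geometrically. The iterates converge to a map $f$ with $E(f)=0$. By (i) this map is constant, and its value is a fixed point of $G'_\Lambda$.
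\end{proof}

\begin{Lem}\label{cut}
For every subgroup $H\leq G'$, every $H$-cut $W$ of $X$ is trivial.
\end{Lem}
\begin{proof}
We are free to change $W$ on $H$-invariant $H$-finite sets. A leaf which meets both $W$ and $W^c$ contains an edge of $\delta W$, so such leaves lie in finitely many $H$-orbits. By Lemmas \ref{side} and \ref{leaf}, each of them lies in $W$ or in $W^c$ up to an $H$-finite set. So we may assume that every leaf has all its vertices in $W$ or all in $W^c$.

Each $T_i(x)$ is a quotient of $T$, so it is either active or contained in $H$. If $i,j$ are tied at the vertex below $x$ and $T_i(x),T_j(x)$ are both active, then they have the same side. For $x$ over $v$, we say that the signed color $i=(v,c,\epsilon)$ is \emph{active at $x$} if $T_i(x)$ is active, and we speak of its side accordingly.

Call a node $x$ \emph{bad} if some signed color $i$ is active at $x$ and its side does not contain $x$. The corresponding lift of $K_i$ then meets both $W$ and $W^c$, so it contains an edge of $\delta W$. Such lifts lie in finitely many $H$-orbits, and in each of them the vertices which are not on its side form an $H$-finite set. Hence the set of bad nodes is $H$-finite.

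Let $\Lambda$ be a leaf containing a bad node. To fix notation, say that its vertices lie in $W^c$. We make two observations about a node $x\in\Lambda$.

First, \emph{if $x$ is bad then $A(x)\leq H$.} Indeed, an active $T_\kappa(x)$ preserves $\Lambda$, so its side is $W^c$. But by (R2) it is tied to a signed color whose side is $W$.

Second, \emph{if $A(x)\leq H$ and a signed color $i$ of sign $\epsilon$ is active at $x$, then at each adjacent node some signed color of sign $\epsilon$ is active, and all such have the same side as $i$.} Indeed, if none were active, (R6) would give $T_i(x)\leq H$. The statement on sides is (R3).

Now start at a bad node, with an active signed color of sign $\epsilon$ and side $W$. Apply the two observations along the moves in (i). A move of the second kind is made by an element of $H$, so it preserves activity and sides. We find that every node $x\in\Lambda$ has $A(x)\leq H$ and carries an active signed color of sign $\epsilon$, and that all of these have side $W$. In particular all nodes of $\Lambda$ are bad, so $\Lambda$ is $H$-finite. An element of $H$ which takes a node of $\Lambda$ into $\Lambda$ preserves $\Lambda$. Hence $H_\Lambda=H\cap G'_\Lambda$ has finite index in $G'_\Lambda$. By (ii) it contains $N\cap G'_\Lambda$.

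We claim that every active signed color on $\Lambda$ has side $W$. If not, there is one of sign $-\epsilon$ with side $W^c$. By the second observation and (i), every node of $\Lambda$ then carries an active signed color of sign $-\epsilon$, and all of these have side $W^c$. So two active signed colors of opposite signs, at equal or adjacent nodes of $\Lambda$, are never tied. By (R4) their colors do not conflict. It follows that at each node $x\in\Lambda$ there is a single color $c(x)$ such that the active signed colors at $x$ are exactly the two with color $c(x)$, and that $c(x),c(x')$ do not conflict when $x,x'$ are adjacent.

The map $x\mapsto c(x)$ is $H_\Lambda$-equivariant. The subgroup $N\cap G'_\Lambda$ acts trivially on colors, so by (ii) $c(x)$ depends only on the vertex of $Y$ below $x$. We have obtained a coloring of $Y$ which is invariant under the image of $H_\Lambda$, a finite index subgroup of $Q'$. This contradicts Lemma \ref{color} and proves the claim.

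We now add the vertices of the leaves $h\Lambda$, $h\in H$, to $W$. This is an $H$-finite change, so it does not affect sides. By the claim these leaves no longer contain bad nodes, and no new bad node appears. After finitely many such changes there are no bad nodes at all.

At this stage $\delta W$ is empty. Indeed, an edge of $X$ lies either in a leaf or in a lift of some $K_i$ with $i$ a signed color. If the stabilizer of this lift is active, then all its vertices lie on its side, since none is bad. If it is not active, then it is contained in $H$, so all the vertices lie in one $H$-orbit. Since $X$ is connected, $W$ or $W^c$ is empty. The original cut was therefore trivial.
\end{proof}

By Lemma \ref{cut}, $G'$ has no codimension 1 subgroup.
\end{proof}

\begin{Cor}
None of the following properties is a quasi-isometry invariant of one-ended hyperbolic groups: having a codimension 1 subgroup; having a quasi-convex codimension 1 subgroup; having a finite index subgroup which splits; having a finite index subgroup which splits over a quasi-convex subgroup. For every $n$, each of them fails to be invariant among groups whose boundary has dimension at least $n$.
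\end{Cor}
\begin{proof}
The groups $G,G'$ are quasi-isometric, and $G$ has all four properties. A codimension 1 subgroup of a finite index subgroup of $G'$ would have codimension 1 in $G'$, so $G'$ has none of them. In particular $G'$ is one-ended, and hence so is $G$. If $J$ is the fundamental group of a closed hyperbolic $(n+1)$-manifold, then $\dim\bd G=\operatorname{cd}G-1\geq n$ by \cite{BM}.
\end{proof}

\begin{Rem}
The groups $G,G'$ are uniform lattices in the locally compact group $\operatorname{Aut}(X)$, and $G$ splits. So $G'$ does not have property $(T)$. Both groups contain infinite subgroups with property $(T)$, so neither acts properly on a $CAT(0)$ cube complex. Our examples therefore do not decide whether property $(T)$, or cubulability, is a quasi-isometry invariant of hyperbolic groups. The edge group $C$ also contains copies of $T$, and we do not know whether Theorem \ref{main} can hold with $C$ free.
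\end{Rem}

\end{document}
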